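# The Eyring–Kramers exponent of a real-analytic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real-analytic potential, with no assumption on its critical set. We prove that every nonzero exponentially small eigenvalue of the Witten Laplacian, in every form degree, equals $h^{\alpha+o(1)}e^{-2S/h}$ for some real $\alpha$. For functions, the error is at most a power of $|\log h|$. The exponents come from a max–min problem for cubical cocycles. We also show that the expected sharper law $Ch^{\alpha}|\log h|^{\beta}e^{-2S/h}$, with $\alpha$ rational, is false. For polynomial double wells on $\mathbb R^3$, the exponent $\alpha$ can be irrational, and powers of $\log|\log h|$ can occur.

## 1. Introduction

Let $M$ be a closed Riemannian manifold and $f:M\to\mathbb R$. Give differential forms the norm
$$\|\omega\|^2=\int_M|\omega|^2e^{-2f/h},$$
and let $\mathrm d^*$ be the adjoint of $\mathrm d$ for this norm. The Witten Laplacian on $p$-forms is $\Delta_f^{(p)}=h^2(\mathrm d\mathrm d^*+\mathrm d^*\mathrm d)$. In degree $0$ it is unitarily equivalent to $-h^2\Delta+|\nabla f|^2-h\Delta f$. Its exponentially small eigenvalues, divided by $h$, are the metastable relaxation rates of $\mathrm dX=-2\nabla f\,\mathrm dt+\sqrt{2h}\,\mathrm dB$.

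### Previous results

For Morse functions, the Eyring–Kramers law $\lambda\sim Che^{-2S/h}$ is due to Bovier–Gayrard–Klein [BGK] and Helffer–Klein–Nier [HKN]. Michel [Mic] treated the non-generic case, and Le Peutrec–Nier–Viterbo [LNV1] treated $p$-forms.

The known laws for degenerate potentials assume a local model at the saddles.

- Berglund–Gentz [BG] and Delande [De] treat certain polynomial normal forms.
- Avelin–Julin–Viitasaari [AJV] compute capacities of saddles modelled on $G(x')-g(x_1)$, with $G$ and $g$ convex.
- Assal–Bony–Michel [ABM] treat Morse–Bott functions.
- Wang–Zhu [WZ] obtain transition times for singular analytic wells separated by one nondegenerate saddle.

Much less is known without a local model. In degree $0$, the prefactor $\lambda e^{2S/h}$ lies between two different powers of $h$ [HKS, Mi]. In all degrees there is the Arrhenius law of [LNV2], which we use under the following hypothesis.

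**(H)** $M$ is real-analytic, with a smooth metric. The function $f$ is Lipschitz and subanalytic. Outside finitely many *exceptional* levels $f=c_1,\dots,f=c_J$, it is smooth with $\nabla f\neq0$.

Every real-analytic $f$ satisfies (H). Write $M^a=\{f<a\}$. For an exceptional value $c$, put
$$H^p_c=H^p(M^{c+b},M^{c-b'};\mathbb R).$$
This space does not depend on $b,b'>0$, provided $c$ is the only exceptional value in $[c-b',c+b]$.

**Theorem** ([LNV2, §1.3]). *For every small $\epsilon>0$ and then all small $h$, the operator $\Delta_f^{(p)}$ has exactly $\sum_c\dim H^p_c$ eigenvalues in $[0,e^{-\epsilon/h}]$. The nonzero ones satisfy $h\log\lambda\to-2S$, where $S$ runs over the lengths of the finite bars of the persistence barcode of $f$ having an endpoint of degree $p$.*

We call these eigenvalues *small*. As [ABM] points out, this general theory does not identify the power of $h$ in the prefactor. To my knowledge, it was not known that such a power exists, even for the spectral gap of a polynomial double well.

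### New results

**Theorem A.** *Assume (H), and let $M$ be analytically embedded in $\mathbb R^n$. Let $\lambda_j^{(p)}(h)$ be the $j$-th nonzero small eigenvalue of $\Delta_f^{(p)}$, and let $S$ be its Arrhenius rate. There are $\alpha\in\mathbb R$ and $C>0$ such that the following hold for small $h$.*

*(a) If $p=0$, then*
$$|\log h|^{-C}\le\frac{\lambda^{(0)}_j(h)}{h^{\alpha}e^{-2S/h}}\le|\log h|^{C}.$$

*(b) For every $p$,*
$$\lambda^{(p)}_j(h)=h^{\alpha}e^{-2S/h}\exp O\big(|\log h|^{n/(n+1)}\big)=h^{\alpha+o(1)}e^{-2S/h}.$$

*(c) Statement (a) also holds on $\mathbb R^d$ for every real-analytic $f$ satisfying the confining assumption of [ABM]: outside a compact set, $f\ge-C$, $|\nabla f|\ge1/C$ and $|\operatorname{Hess}f|\le C|\nabla f|^2$.*

Critical sets may be singular and non-isolated, saddles may branch, and critical values or barrier heights may coincide. Formulas (4.2) and (5.2) below describe the exponents.

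Laplace integrals of analytic functions have prefactors $Ch^a|\log h|^b$, with $a$ rational and $b$ an integer [AGV]. It is natural to expect the same for eigenvalues. The next theorem refutes this in two ways. We write $\asymp$ for equality up to constant factors.

**Theorem B.** *For $\kappa>0$ and $\nu\in\{1,2\}$, let*
$$f(x,y,z)=(1+\kappa)(y^3-x^6)^2-\kappa x^{12}+x^{14}+y^{2\nu}z^2+z^8 .$$
*This polynomial is confining. Its critical points are two nondegenerate minima and the origin. Put $\vartheta=\kappa/(1+\kappa)$ and $S=\frac\kappa7(\frac{6\kappa}7)^6$. The spectral gap of $\Delta_f^{(0)}$ satisfies*
$$\lambda(h)\asymp h^{\frac34-\frac{\vartheta}{48}}\,|\log h|^{\frac14+\frac{2\vartheta}3}\,e^{-2S/h}\qquad(\nu=2),$$
$$\lambda(h)\asymp h^{\frac{11}{12}}\,|\log h|^{\vartheta}\,\big(\log|\log h|\big)^{\frac5{12}+\frac\vartheta2}\,e^{-2S/h}\qquad(\nu=1).$$

For $\nu=2$, the exponent fills an interval while the Newton polyhedron stays fixed. For $\nu=1$, no law of the form $h^\alpha|\log h|^\beta e^{-2S/h}$ holds, even up to constants.

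We do not determine the exact logarithmic factor or the leading constant in general. We also leave open whether the error in (b) is always polylogarithmic.

### Method

Proposition 3 replaces the missing normal form. It gives $h$-dependent coordinates on a fixed cube in which, up to logarithms, the metric is $\sum h^{2a_i(t)}\mathrm dt_i^2$ and the Gibbs weight near a critical level is $h^{b(t)}$. The functions $a_i$ and $b$ are Lipschitz and independent of $h$. In these coordinates, energy minimization becomes a max–min problem that does not involve $h$.

The construction combines Valette's Lipschitz geometry with a reparametrization in the spirit of Yomdin and Gromov. The passage between forms and cochains follows Whitney and Federer–Fleming. The separation of local analysis from global topology follows Barannikov [Ba] and [LNV2].

## 2. Subanalytic preliminaries

"Definable" means globally subanalytic. Families are indexed by $\eta\in(0,\eta_0)$, and $\eta_0$ is decreased when needed. Constants $C$ do not depend on $\eta$. Put
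$$L=\log(1/\eta),\qquad \varepsilon=\frac{\log L}{L}.$$
A tilde marks the same quantities for a second parameter $\tilde\eta$.

We use standard facts about definable functions [vdD, V2]: cell decomposition, uniform bounds on the number of intervals of monotonicity, Puiseux expansions, and definability of McShane's Lipschitz extension. Also, a definable family of continuous maps is jointly continuous for small $\eta$. We need two deeper theorems.

**(P) Preparation** ([LR]; see [CM, §2]). Let finitely many definable functions $g(b,s)$, $s\in[0,1]$, be given. The parameter set has a finite definable partition such that, over each piece, $[0,1]$ is cut into intervals by finitely many definable functions of $b$. On each open interval, every $g$ has the form
$$g=\mu_0\,U(\mu_1,\dots,\mu_r),\qquad \mu_j=c_j(b)\,\varsigma^{q_j},\qquad \varsigma=|s-\theta(b)| .$$
Here $q_j\in\mathbb Q$, the functions $c_j$ and $\theta$ are definable, and the common centre $\theta(b)$ lies outside the interval. The monomials $\mu_1,\dots,\mu_r$ are bounded, and $U$ is analytic and nowhere zero near the closure of their range.

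**(V) Regular vectors** ([V1, Theorem 2.2]; see also [V2, §3.1]). Let $Z_\eta\subset\mathbb R^n$ be a definable family of sets with empty interior. There is a definable, uniformly bi-Lipschitz family of homeomorphisms of $\mathbb R^n$ that maps $Z_\eta$ into the graphs of finitely many definable, uniformly Lipschitz families of functions $\mathbb R^{n-1}\to\mathbb R$.

In particular, $Z_\eta$ is *uniformly porous*: every ball of radius $r$ contains a ball of radius $r/C$ that misses $Z_\eta$.

**Definition.** An *observable* is a uniformly bounded family of functions $G_\eta$ which is either definable, or equal to $\log g_\eta/\log\eta$ with $g$ positive and definable. It is *moderate* if $G_\eta$ is $\eta^{-C}$-Lipschitz.

**Lemma 1.** *Let $G$ be a finite vector of observables on $\mathbb R^n$. There is a definable family of closed sets $Z_\eta$ with empty interior, outside which $G_\eta$ is $C^1$ and $|\nabla G_\eta|\le C/\operatorname{dist}(\cdot,Z_\eta)$.*

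*Proof.* By cell decomposition, choose $Z_\eta$ so that outside it each component of $G$ is $C^2$ and each $\partial_i^2G$ has locally constant sign. For logarithmic components this is possible because $\partial_i^2\log g$ is definable. On a coordinate segment avoiding $Z_\eta$, each component is bounded and is convex or concave. Its derivative at the midpoint is therefore at most $C$ divided by the length of the segment. ∎

The Fréchet distance $d_F$ between two curves is the infimum of their uniform distance over continuous nondecreasing surjective reparametrizations.

**Lemma 2.** *Let $\Gamma_{\eta,x}(s)$, with $(x,s)\in\mathbb R^k\times[0,1]$, be a finite vector of moderate observables, viewed as a family of curves in $s$. There is a finite vector $\mathcal A$ of moderate observables on $\mathbb R^k$ such that*
$$d_F(\Gamma_{\eta,x},\Gamma_{\tilde\eta,\tilde x})\le C\big(|\mathcal A_\eta(x)-\mathcal A_{\tilde\eta}(\tilde x)|+\varepsilon+\tilde\varepsilon\big).\tag{2.1}$$

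*Proof. Step 1: a vector $\mathcal A$ that need not be moderate.* Apply (P), with $b=(\eta,x)$, to the definable functions underlying $\Gamma$. On each interval, $\varsigma$ is monotone in $s$ and ranges over some $(\varsigma_-,\varsigma_+)$. Refine the partition so that, on each piece, either $\varsigma_-\equiv0$ or $\varsigma_->0$.

Put the indicator functions of the pieces into $\mathcal A$. Since $\Gamma$ is bounded, it now suffices to compare corresponding arcs over two points of the same piece.

A definable component of $\Gamma$ is a Lipschitz function of finitely many bounded monomials. Indeed, $\mu_0$ is bounded because $|U|$ is bounded below. Choose a rational $q>0$ that does not exceed any nonzero $|q_j|$, and put
$$X_+=(\varsigma/\varsigma_+)^q,\qquad X_-=(\varsigma_-/\varsigma)^q .$$
A bounded monomial is either independent of $\varsigma$, or equals an endpoint value times $X_\pm^{|q_j|/q}$. Put these values into $\mathcal A$. To compare the definable components, it then suffices to compare $X_+$ and $X_-$.

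A logarithmic component is, up to $O(1/L)$, an affine function of $\log\varsigma$ with slope $O(1/L)$. Put its two endpoint values into $\mathcal A$. Finally, put $(\varsigma_-/\varsigma_+)^{q/2}$ into $\mathcal A$.

If $\varsigma_-\equiv0$, then $X_-=0$, and boundedness forces the slopes to vanish. Matching points with equal $X_+$ proves (2.1).

Otherwise, let $t=q\log(\varsigma/\varsigma_-)\in[0,l]$. Then $X_-=e^{-t}$ and $X_+=e^{t-l}$, and $e^{-l/2}$ is a component of $\mathcal A$. Assume $l\le\tilde l$. Put $L_*=\min(L,\tilde L)$ and $D=\min(l/2,\log L_*)$. Match the initial intervals of length $D$ by translation, and likewise the final ones. Match the middle intervals affinely.

On the initial and final intervals, logarithmic components stay within $O(\varepsilon+\tilde\varepsilon)$ of their endpoint values. In the middle they are affine up to $O(1/L_*)$. So they satisfy the required bound.

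On the initial interval $X_-=\tilde X_-$. Elsewhere there are two cases.

- If $D=\log L_*$, both $X_-$ and $\tilde X_-$ are at most $1/L_*$.
- If $D=l/2$, then $t\ge l/2$ and $0\le\tilde t-t\le\tilde l-l$, so
$$0\le X_--\tilde X_-\le e^{-l/2}(1-e^{l-\tilde l})\le2(e^{-l/2}-e^{-\tilde l/2}).$$

The argument for $X_+$ is symmetric. This proves (2.1) for a vector of observables, which we call $\mathcal A^0$.

*Step 2: making the vector moderate.* There is nothing to do if $k=0$. Otherwise, apply Lemma 1 to $\mathcal A^0$ to obtain $Z_\eta$. Fix an integer $N$ such that $\Gamma$ is $\eta^{1-N}$-Lipschitz, and put
$$\chi_\eta=\min\big(1,\eta^{-N-1}\operatorname{dist}(\cdot,Z_\eta)\big).$$
By boundedness and Lemma 1, $\mathcal A^0$ is $\eta^{-C}$-Lipschitz on $\{\chi\ge1/2\}$. Extend it from this set to a moderate vector $\mathcal A^1$, by McShane's formula and truncation. For a logarithmic component, extend the underlying function $g$ and truncate it between $\eta^C$ and $\eta^{-C}$, with $C$ an integer.

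By uniform porosity, there is a finite subset $\mathcal N$ of the unit ball such that, for all $\eta$ and $x$, some $e\in\mathcal N$ satisfies $\chi_\eta(x+\eta^Ne)=1$. Define
$$\mathcal A_\eta(x)=\big(\mathcal A^1_\eta(x+\eta^Ne),\ \chi_\eta(x+\eta^Ne)\big)_{e\in\mathcal N}.$$
We may assume that $|\mathcal A_\eta(x)-\mathcal A_{\tilde\eta}(\tilde x)|\le1/2$. Then, for some $e$, both $x+\eta^Ne$ and $\tilde x+\tilde\eta^Ne$ lie where $\mathcal A^1=\mathcal A^0$. Apply Step 1 at these two points. The translations move the curves by at most $\eta$ and $\tilde\eta$ respectively. ∎

## 3. Logarithmic coordinates

**Proposition 3.** *Let $G$ be a finite vector of moderate observables on $\mathbb R^n$, let $B\subset\mathbb R^n$ be bounded, and put $Q=[0,1]^n$. There are bi-Lipschitz embeddings $\Phi_\eta:Q\to\mathbb R^n$, jointly continuous in $(\eta,t)$, whose images contain $B$. There are also Lipschitz functions $a_1,\dots,a_n,G_0$ on $Q$, independent of $\eta$, such that*
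$$L^{-C}\sum_i\eta^{2a_i}\mathrm dt_i^2\le\Phi_\eta^*|\mathrm dx|^2\le L^{C}\sum_i\eta^{2a_i}\mathrm dt_i^2\quad\text{a.e.},\tag{3.1}$$
$$|G_\eta\circ\Phi_\eta-G_0|\le C\varepsilon.\tag{3.2}$$

*Proof.* We use induction on $n$. For $n=0$, Puiseux expansion gives $G_\eta=G_0+O(1/L)$. Let $n\ge1$ and write $x=(x',y)$. Derivatives of Lipschitz functions are taken almost everywhere.

*Step 1: walls.* Apply Lemma 1 and then (V), normalizing the homeomorphisms to fix the origin. Such a change of variables affects neither the proposition nor the gradient bound of Lemma 1. We may therefore assume that $Z_\eta$ lies in finitely many uniformly Lipschitz graphs $y=\xi_j(x')$.

Let $B\subset B'\times[-b,b]$, with $B'$ bounded. Truncate the $\xi_j$ to $[-b,b]$, add the constants $\pm b$, and sort the resulting functions pointwise. Fix an integer $N\ge1$ such that $G$ is $\eta^{-N}$-Lipschitz, and replace $\xi_j$ by $\xi_j+2j\eta^N$, for $j=0,1,\dots$.

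Cut each slab between consecutive walls in the middle. This gives finitely many half-slabs
$$y=\xi(x')\pm r,\qquad0\le r\le W(x'),$$
where $W$ is uniformly Lipschitz and $\eta^N\le W\le C$. In the coordinates $(x',r)$, Lemma 1 and moderateness give
$$|\nabla G|\le C/(r+\eta^N).\tag{3.3}$$

*Step 2: the vertical coordinate.* The components of $G$ are bounded and have boundedly many intervals of monotonicity in $r$. Hence the sum of their variations on $[0,W]$ is at most some integer $C_0$. Set
$$T=C_0+N+2,\qquad N'=T+N+1,\qquad R=r+\eta^{N'},\qquad a(r)=\frac{\log R}{\log\eta}.$$
Consider the curve $r\mapsto(G(x',r),a(r))$, traversed from $r=W$ to $r=0$. Let $\mathcal V(x',r)$ be its $\ell^1$-length between $W$ and $r$. Then
$$\frac1{LR}\le-\partial_r\mathcal V\le\frac CR,\qquad|\nabla_{x'}\mathcal V|\le\frac CR.\tag{3.4}$$
The first estimate follows from (3.3) and $a'=-1/(LR)$. The second follows from (3.3), the Lipschitz bound on $W$, and the inequality
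$$|\operatorname{Var}g-\operatorname{Var}\tilde g|\le2m\sup|g-\tilde g|,\tag{3.5}$$
which holds for functions with at most $m$ intervals of monotonicity.

We have $-1\le a(W)\le N$ and $a(0)=N'$, so $\mathcal V(x',0)>T$. For $\tau\in[0,T]$, define $r=\rho(x',\tau)$ by $\mathcal V(x',r)=\tau$. The choice of $T$ gives
$$a_T(x'):=a(\rho(x',T))\in[N+1,N'-1].$$
For $\tau\in[T,T+1]$, define $\rho$ by
$$a(\rho)=(T+1-\tau)\,a_T+(\tau-T)\,N'.$$
Thus $\rho$ decreases from $W$ to $0$ as $\tau$ runs over $[0,T+1]$. Moreover,
$$R/C\le-\partial_\tau\rho\le CLR,\qquad|\nabla_{x'}\rho|\le CL.\tag{3.6}$$
For $\tau\le T$, this follows from (3.4). For $\tau\ge T$, write $R_T=\eta^{a_T}$. Then $-\partial_\tau R=(N'-a_T)LR$ and $|\nabla_{x'}R|\le(R/R_T)|\nabla R_T|$, with $R\le R_T$.

*Step 3: dependence on the parameters.* Let $\Theta_\eta(x',\tau)$ be the value of $(G,a)$ at $r=\rho(x',\tau)$. Apply Lemma 2 to the curves of Step 2, parametrized by $r=(1-s)W$. Collect the resulting observables, for all half-slabs, into one vector $\mathcal A$. We claim that
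$$|\Theta_\eta(x',\tau)-\Theta_{\tilde\eta}(\tilde x',\tilde\tau)|\le C\big(|\mathcal A_\eta(x')-\mathcal A_{\tilde\eta}(\tilde x')|+|\tau-\tilde\tau|+\varepsilon+\tilde\varepsilon\big).\tag{3.7}$$

Suppose two of the curves are uniformly $\delta$-close after reparametrization. By (3.5), their partial lengths differ by $O(\delta)$. Hence their arclength parametrizations are $O(\delta)$-close, which proves (3.7) on $[0,T]$.

For $\tau\ge T$ we have $r\le\eta^{N+1}$, so $G$ is within $C\eta$ of its value at $\tau=T$. There $a$ is given by the affine formula above. This proves (3.7) in general.

*Step 4: assembly.* The induction hypothesis, applied to $\mathcal A$ and $B'$, gives $\Phi'_\eta$ and $a_1,\dots,a_{n-1}$. Concatenate the $\tau$-intervals of the half-slabs, oriented so that $y$ increases, and rescale their union to $[0,1]$. This gives a function $y=y_\eta(x',t_n)$. Put
$$\Phi_\eta(t',t_n)=\big(\Phi'_\eta(t'),\,y_\eta(\Phi'_\eta(t'),t_n)\big).$$
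This is a bi-Lipschitz embedding whose image contains $B$. It is jointly continuous, because $\mathcal V$ is jointly continuous by (3.5).

The functions $\Theta_\eta$ agree at the interfaces of the half-slabs, so they define a continuous function on $Q$. By (3.7) and the induction hypothesis,
$$|\Theta_\eta(t)-\Theta_{\tilde\eta}(\tilde t)|\le C(|t-\tilde t|+\varepsilon+\tilde\varepsilon).$$
Thus $\Theta_\eta$ converges, with error $O(\varepsilon)$, to a Lipschitz function $(G_0,a_n)$. This gives (3.2).

Since $\eta^{\varepsilon}=1/L$, we also get $L^{-C}\le R/\eta^{a_n}\le L^C$. Together with (3.6) and the induction hypothesis, this gives (3.1). ∎

## 4. The exponents of a critical level

Assume (H). Fix $\delta>0$ such that distinct exceptional values are more than $10\delta$ apart. A *standard representative* of $\xi\in H^p_c$ is a smooth form on $M$ which vanishes on $M^{c-\delta}$, is closed on $M^{c+5\delta}$, and represents $\xi$. With $C$ sufficiently large, put
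$$\Lambda_p=|\log h|^C\quad(p\le1),\qquad\Lambda_p=\exp\big(C|\log h|^{n/(n+1)}\big)\quad(p\ge2).$$

We use Whitney's *flat forms*, which are the bounded forms with bounded weak differential. They pull back under Lipschitz maps, satisfy Stokes' formula, and compute real cohomology [Wh]. The norm $\|\cdot\|_\infty$ is unweighted.

**Proposition 4.** *The space $H^p_c$ has a basis $(\xi_k)$ and real numbers $(\gamma_k)$, both independent of $h$, with the following property. Put $w_k=h^{\gamma_k}e^{-c/h}$, and fix standard representatives $\omega_k$ of $\xi_k$. For small $h$, there are flat $(p-1)$-forms $\theta_k$ and linear functionals $\ell_k$ on $p$-forms such that:*

*(i) $\theta_k=0$ on $M^{c-4\delta}$, and*
$$\|\theta_k\|_\infty+\|\mathrm d\theta_k\|_\infty\le h^{-C},\qquad\|\omega_k+\mathrm d\theta_k\|\le\Lambda_pw_k;$$

*(ii) $\ell_k(\omega)$ depends only on the restriction of $\omega$ to $M^{c+\delta}$, and*
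$$w_k|\ell_k(\omega)|\le\Lambda_p\|\omega\|,\qquad|\ell_k(\omega)|\le h^{-C}\|\omega\|_\infty,\qquad w_k|\ell_k(\mathrm d\theta)|\le e^{-\delta/h}\|\theta\|;$$

*(iii) $\ell_k(\omega_j+\mathrm d\theta_j)=\delta_{jk}$.*

*Proof.* We may take $c=0$.

*Step 1: a fixed polyhedral pair.* Dilate the embedding so that $\{\operatorname{dist}(\cdot,M)<5\}$ is a tubular neighbourhood, with analytic projection $\pi$. Using the induced metric on $M$ changes norms only by constant factors.

Extend $f\circ\pi$ from the tube of radius $4$ to a bounded definable Lipschitz function $F$ on $\mathbb R^n$. Apply Proposition 3 to this tube and to the observables
$$\varrho=\min(4,\operatorname{dist}(\cdot,M)),\qquad F,\qquad u=\max(-1,\min(1,F/\eta)).$$
Call their limits $\varrho_0,F_0,u_0$, and put $\Psi_\eta=\pi\circ\Phi_\eta$. By invariance of domain, $\varrho_0=4$ on $\partial Q$.

Fix an integer $m_0$ so large that $\varrho_0$, $F_0/\delta$ and $u_0$ vary by less than $1/100$ over distances at most $4\sqrt n/m_0$. In the grid of mesh $1/m_0$, define:

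- $X$, the union of the closed $n$-cubes that meet $\{\varrho_0\le2,\ F_0\le3\delta\}$;
- $Y$, the union of the $n$-cubes of $X$ that meet $\{F_0\le-3\delta\}$.

For small $\eta$, (3.2) gives
$$\Phi_\eta(X)\supset\{\varrho\le1,\ F\le2\delta\},\qquad\Phi_\eta(Y)\supset\{\varrho\le1,\ F\le-4\delta\}.$$
The $\sqrt n/m_0$-neighbourhoods of $X$ and $Y$ lie in $Q$, and $\Psi_\eta$ maps them into $M^{4\delta}$ and $M^{-2\delta}$ respectively. By continuity in $\eta$, the induced map $\Psi^*:H^p_0\to H^p(X,Y)$ does not depend on $\eta$.

Let $a_*=\sup\sum_i|a_i|$ and $K=20(1+a_*)$. Link $\eta$ to $h$ by
$$h=\eta/(KL),\qquad\text{so that}\qquad e^{-F/h}=\eta^{KF/\eta}.$$
Thus $e^{-F/h}\le\eta^{Ku}$ where $u>-1$, and $e^{-F/h}\ge\eta^{Ku}$ where $u<1$.

For $I\subset\{1,\dots,n\}$ with $|I|=p$, put
$$\varphi_I=Ku_0+\tfrac12\sum_{i=1}^na_i-\sum_{i\in I}a_i .$$
For a form $\beta=\sum\beta_I\mathrm dt_I$ on a subset of $Q$, (3.1) and (3.2) give
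$$\int|(\Phi_\eta)_*\beta|^2\eta^{2Ku}\,\mathrm dx=L^{O(1)}\sum_I\int|\beta_I|^2\eta^{2\varphi_I}\,\mathrm dt.\tag{4.1}$$

*Step 2: the max–min problem.* Subdivide the grid to mesh $1/m$, where $m$ is a multiple of $m_0$. If a $p$-face $\sigma$ is parallel to the directions $I$, let $\varphi(\sigma)$ be the value of $\varphi_I$ at its centre. For $\xi\in H^p_0$, define
$$v_m(\xi)=\max_{[\mathbf c]=\Psi^*\xi}\ \min_{\mathbf c(\sigma)\ne0}\varphi(\sigma),\qquad v(\xi)=\lim_{m\to\infty}v_m(\xi).\tag{4.2}$$
Here $\mathbf c$ runs over the real cubical cocycles of $(X,Y)$.

We first show that $|v_m(\xi)|\le K/3$ for $\xi\ne0$. Let $X^\pm$ be the union of the original $n$-cubes of $X$ that meet $\{u_0\le\pm1/4\}$. Both sets contain $Y$.

- The map $\Psi_\eta$ sends $X^-$ into $M^{-\eta/8}$. So $\Psi^*\xi$ has a representative vanishing on $X^-$. This gives $v_m\ge-K/4-a_*$.
- The inclusion $(M^{\eta/8},M^{-4\delta})\to(M^{4\delta},M^{-2\delta})$ is an isomorphism in cohomology, and it factors through $(X^+,Y)$ by $\Phi_\eta^{-1}$ and $\Psi_\eta$. So no representative vanishes on $X^+$. This gives $v_m\le0.26K+a_*$.

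Next we show that the limit exists. Let $\mathcal W\mathbf c$ be the cubical Whitney form of $\mathbf c$. A face with directions $I$ and edges $\sigma_i$ contributes $\mathbf c(\sigma)\bigwedge_{i\in I}m\mathbf 1_{\sigma_i}\mathrm dt_i$, multiplied by the hat functions in the other variables. The map $\mathcal W$ commutes with $\mathrm d$ and preserves cohomology classes.

Integrate $\mathcal W\mathbf c$ over the faces of another grid, of mesh $1/m'$. The resulting cocycle is supported on faces parallel to, and within $\sqrt n/m$ of, faces in the support of $\mathbf c$. Since the $\varphi_I$ are Lipschitz, $|v_m-v_{m'}|\le C_1(1/m+1/m')$. Hence $v$ exists, and $|v-v_m|\le C_1/m$ on nonzero classes.

The function $v$ is invariant under nonzero scalars and satisfies $v(\xi+\xi')\ge\min(v(\xi),v(\xi'))$. So the sets $\{v\ge\gamma\}$ form a flag of subspaces. Choose a basis $(\xi_k)$ adapted to this flag, and put $\gamma_k=v(\xi_k)$. Then
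$$v\Big(\sum x_k\xi_k\Big)=\min\{\gamma_k:x_k\ne0\}.$$

*Step 3: cocycles and dual cycles.* By definition, $\Psi^*\xi_k$ has a representative $\mathbf c_k$ supported on faces with $\varphi\ge\gamma_k-C_1/m$.

There is also a relative cycle $\mathbf z_k$, supported on $\Sigma=\{\sigma:\varphi(\sigma)\le\gamma_k+C_1/m\}$, such that $\langle\Psi^*\xi_j,\mathbf z_k\rangle=\delta_{jk}$. To see this, suppose $\Psi^*\xi$ annihilates every relative cycle supported on $\Sigma$. By linear algebra, a representative of $\Psi^*\xi$ then agrees on $\Sigma$ with a coboundary. Hence $v_m(\xi)>\gamma_k+C_1/m$. It follows that $v(\xi)>\gamma_k$, so the $k$-th coordinate of $\xi$ vanishes. The $k$-th coordinate functional is therefore given by a cycle supported on $\Sigma$.

We now bound the coefficients. Let $\Delta_m\ge1$ bound all minors of the coboundary matrix $C^{p-1}(X,Y)\to C^p(X,Y)$.

- For $p\le1$ we can take $\Delta_m=1$, because incidence matrices of directed graphs are totally unimodular.
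- In general we can take $\Delta_m=e^{Cm^n}$, by Hadamard's inequality.

We claim that $\mathbf c_k$ and $\mathbf z_k$ can be chosen with coefficients at most $(m\Delta_m)^C$ for large $m$.

For $\mathbf c_k$, interpolate a fixed representative from mesh $1/m_0$ to get a representative $\mathbf c^0$ with bounded coefficients. The system $\mathrm d\mathbf b=-\mathbf c^0$ on the forbidden faces is solvable. Cramer's rule gives a solution of size at most $Cm^n\Delta_m$.

For $\mathbf z_k$, Cramer's rule shows that the relative cycles supported on $\Sigma$ are spanned by integer cycles with coefficients at most $\Delta_m$. Their pairings with a fixed basis of integral classes in $H^p_0$ are integer vectors of size at most $Cm^n\Delta_m$. Cramer's rule in this space of fixed dimension proves the claim.

From now on, take $m\asymp L$ if $p\le1$, and $m\asymp L^{1/(n+1)}$ otherwise. Every factor of the form $(Lm\Delta_m)^C\eta^{-C/m}$ is then bounded by $\Lambda_p$. So is the ratio between $\eta^{\gamma_k}$ and $h^{\gamma_k}$.

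Since $|\gamma_k|\le K/3$ and $a_*\le K/20$, for small $h$ we have
$$u\circ\Phi_\eta>-1\ \text{near }\operatorname{supp}\mathbf c_k,\qquad u\circ\Phi_\eta<1\ \text{near }\operatorname{supp}\mathbf z_k,\tag{4.3}$$
where "near" means within distance $\sqrt n/m$.

*Step 4: the forms.* Let $P_x$ be the orthogonal projection onto the normal space of $M$ at $x$. For a form $\beta$ on the unit tube, let $\mathcal M\beta$ be the average, over $|e|\le1$, of its pullbacks by $x\mapsto x+P_xe$. Then $\mathcal M$ commutes with $\mathrm d$, and $\mathcal M\pi^*=\mathrm{id}$. Also, $|\mathcal M\beta(x)|^2$ is at most $C$ times the integral of $|\beta|^2$ over the unit normal disc at $x$.

The form $\mathcal W\mathbf c_k-\Psi_\eta^*\omega_k$ is exact in the complex of flat forms on $(X,Y)$. This is a fixed Banach complex with finite-dimensional cohomology. By the open mapping theorem, the form equals $\mathrm d\beta_k$, where $\beta_k$ vanishes on $Y$ and $\|\beta_k\|_\infty+\|\mathrm d\beta_k\|_\infty\le h^{-C}$.

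Let $\chi$ be a smooth function equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[3\delta/2,\infty)$. Put
$$\theta_k=\chi(f)\,\mathcal M(\Phi_\eta)_*\beta_k .$$
This form has the support and sup bounds required in (i). On $M^\delta$,
$$\omega_k+\mathrm d\theta_k=\mathcal M(\Phi_\eta)_*\mathcal W\mathbf c_k.\tag{4.4}$$
By (4.1), (4.3) and Step 3, the norm of this form on $M^\delta$ is at most $(Lm\Delta_m)^C\eta^{\gamma_k-C/m}$. On the rest of $M$, the norm of $\omega_k+\mathrm d\theta_k$ is at most $h^{-C}e^{-\delta/h}$. This proves (i).

*Step 5: the functionals.* Define
$$\ell_k(\omega)=m^n\int_{[0,1/m]^n}\Big(\int_{\mathbf z_k+e}\Psi_\eta^*\omega\Big)\mathrm de .$$
By (4.3), this depends only on the restriction of $\omega$ to $M^\eta$.

Let $\sigma$ be a face of $\mathbf z_k$ with directions $I$. By Cauchy–Schwarz, its contribution is at most $(m\Delta_m)^C$ times the unweighted $L^2$ norm of $(\Psi_\eta^*\omega)_I$ on $\sigma+[0,1/m]^n$. On that set, $\varphi_I\le\gamma_k+C/m$. So (4.1) and (4.3) give the first bound in (ii). The second bound holds because $\Psi_\eta$ is $h^{-C}$-Lipschitz.

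The chain $\partial\mathbf z_k$ lies in $Y$. Stokes' formula and the same averaging bound $|\ell_k(\mathrm d\theta)|$ by $h^{-C}$ times the unweighted $L^2$ norm of $\theta$ on $M^{-2\delta}$. That norm is at most $e^{-2\delta/h}\|\theta\|$, which gives the third bound. The first and third bounds extend from smooth forms to $L^2$ and to the domain of $\mathrm d$, by density.

Finally, by (4.3) and (4.4), the form $\omega_j+\mathrm d\theta_j$ is closed on $M^\delta$ and vanishes on $M^{-\eta}$. It represents $\xi_j$ relative to $M^{-4\delta}$, and hence also relative to $M^{-2\delta}$. Each $\Psi_\eta(\mathbf z_k+e)$ is a cycle of $(M^\delta,M^{-2\delta})$ representing the $k$-th vector of the dual basis. This proves (iii). ∎

## 5. Proof of Theorem A

### A finite complex independent of $h$

Order the exceptional values increasingly. Let $\mathcal F_j$ be the complex of smooth forms that vanish on $M^{c_j-\delta}$, and put $\mathcal F_{J+1}=0$. Then $\mathcal F_1$ is the whole de Rham complex, and $\mathcal F_j/\mathcal F_{j+1}$ has cohomology $H^*_{c_j}$.

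Put $E=\bigoplus_jH^*_{c_j}$. We construct a differential $D$ on $E$ that strictly raises $j$, together with a chain map $\iota_0:E\to\mathcal F_1$.

Suppose they are defined on $E_{>j}=\bigoplus_{i>j}H^*_{c_i}$, and that $\iota_0:E_{>j}\to\mathcal F_{j+1}$ is an isomorphism in cohomology. Represent a basis vector $\xi\in H^*_{c_j}$ by $\omega\in\mathcal F_j$ with $\mathrm d\omega\in\mathcal F_{j+1}$. Then
$$\mathrm d\omega=\iota_0\xi'+\mathrm d\beta,\qquad\xi'\in E_{>j},\quad D\xi'=0,\quad\beta\in\mathcal F_{j+1}.$$
Set $\iota_0\xi=\omega-\beta$ and $D\xi=\xi'$. The five lemma allows the induction to continue. Each $\iota_0\xi$ is a standard representative.

Take the union $(\xi_k)$ of the bases given by Proposition 4, over all levels and degrees, and let $\omega_k=\iota_0\xi_k$. Make this basis orthogonal, with $|\xi_k|=w_k$. Extend $\xi_k\mapsto\theta_k$ to a linear map $\theta$, and put
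$$\iota=\iota_0+\mathrm d\theta+\theta D .$$
This is again a chain map.

### Comparison with the small eigenvalues

Fix a degree $p$. Let $\psi_k=\iota\xi_k/w_k$, and let $\zeta_k$ be the form that represents the functional $w_k\ell_k$. We claim that
$$\|\psi_k\|,\|\zeta_k\|\le2\Lambda_p,\qquad\|\mathrm d\psi_k\|,\|\mathrm d^*\zeta_k\|\le e^{-\delta/h},\qquad\langle\psi_j,\zeta_k\rangle=\delta_{jk}+O(e^{-\delta/h}).\tag{5.1}$$

The bounds on $\zeta_k$ are Proposition 4(ii). If $\xi_k$ has level $c$, then $\theta D\xi_k$ vanishes on $M^{c+6\delta}$ and is bounded by $h^{-C}$. Together with Proposition 4(i), this bounds $\psi_k$. The identity $\mathrm d\iota\xi_k=\iota D\xi_k$ then bounds $\mathrm d\psi_k$, because $D$ raises the level by more than $10\delta$.

For the pairing there are three cases.

- If $\xi_j$ and $\xi_k$ have the same level, it equals $\delta_{jk}$ by Proposition 4(iii).
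- If $\xi_j$ has the higher level, it vanishes because the supports are disjoint.
- If $\xi_j$ has the lower level, it is at most $h^{-C}w_k/w_j\le e^{-\delta/h}$.

This proves (5.1).

Let $\Pi$ be the spectral projection onto the small eigenvalues. It commutes with $\mathrm d$. Put $\mathcal G=(\mathrm d\mathrm d^*+\mathrm d^*\mathrm d)^{-1}(1-\Pi)$. By the theorem of [LNV2], the norms of $\mathrm d\mathcal G$ and $\mathrm d^*\mathcal G$ are at most $e^{o(1/h)}$. Therefore
$$\langle(1-\Pi)\psi_j,\zeta_k\rangle=\langle\mathrm d^*\mathcal G\psi_j,\mathrm d^*\zeta_k\rangle+\langle\mathrm d\psi_j,\mathrm d\mathcal G\zeta_k\rangle=o(1).$$
Thus $\langle\Pi\psi_j,\zeta_k\rangle=\delta_{jk}+o(1)$. With (5.1), this gives
$$(C\Lambda_p)^{-1}|\xi|\le\|\Pi\iota\xi\|\le C\Lambda_p|\xi|\qquad(\xi\in E^p).$$

The same theorem shows that $E$ and $\operatorname{Ran}\Pi$ have equal dimensions in each degree. So $\Pi\iota$ is an isomorphism of complexes. Consequently, the singular values of $\mathrm d$ on $\operatorname{Ran}\Pi$ in degree $p$ agree with those of $D:E^p\to E^{p+1}$ up to a factor $C\Lambda_p\Lambda_{p+1}$.

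Let $s_1\ge s_2\ge\cdots$ be the nonzero singular values of $D$ in degree $p$. The product $s_1\cdots s_r$ is the norm of $\bigwedge^rD$. The matrix of $D$ in the basis $(\xi_k)$ does not depend on $h$, so
$$s_1\cdots s_r\asymp\max\Big\{\prod_{k\in I'}w_k\Big/\prod_{k\in I}w_k\ :\ |I|=|I'|=r,\ \det D_{I',I}\ne0\Big\}.\tag{5.2}$$
For small $h$, one fixed term attains the maximum. Taking successive quotients gives $s_r\asymp h^{b_r}e^{-S_r/h}$ for some real $b_r$ and $S_r$.

The nonzero small eigenvalues of $\Delta_f^{(p)}$ are $h^2$ times the squares of the nonzero singular values of $\mathrm d$ on $\operatorname{Ran}\Pi$ in degrees $p-1$ and $p$. This proves (b), with $\alpha=2+2b_r$. For $p=0$, only $\Lambda_0$ and $\Lambda_1$ occur, which proves (a).

### The Euclidean case

A confining $f$ grows at least linearly, and the essential spectrum of $\Delta_f^{(0)}$ is bounded away from $0$ [ABM, §1.2]. The critical set is compact, so there are finitely many critical values. Choose $b$ larger than all of them by more than $1$. Then $B=\{f<b\}$ is a bounded connected smooth domain.

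Regard $\tilde f=\min(f,b)$ as a function on a large flat torus $\mathbb T$. It satisfies (H). Let $\mathcal Q(u)=h^2\|\nabla u\|^2$, and let $\mu_j(\Omega)$ be the min–max values of $\mathcal Q$ on $\Omega=B$, $\mathbb R^d$ or $\mathbb T$. No boundary condition is imposed on $B$, and the weight on $\mathbb T$ is $e^{-2\tilde f/h}$. For $\Omega=\mathbb R^d$ and $\Omega=\mathbb T$ we show that
$$\mu_j(\Omega)\le C\mu_j(B),\qquad\text{and}\qquad\mu_j(B)\le2\mu_j(\Omega)\ \text{ if }\mu_j(\Omega)\le h^3.$$

A function on $B$ has an extension, constant outside a fixed ball, whose unweighted Dirichlet energy is at most $C$ times the original one. The weight outside $B$ is at most its infimum on $B$. This gives the first inequality.

For the second, it suffices to show that $\mathcal Q(u)\le h^3\|u\|^2$ forces the weighted mass of $u$ outside $B$ to be $o(\|u\|^2)$.

On $\mathbb R^d$, take a cutoff $\chi$ equal to $1$ outside $B$ and to $0$ near the critical set. On its support, $|\nabla f|^2-h\Delta f\ge1/C$. Hence
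$$\|\chi u\|^2\le C\mathcal Q(\chi u)\le C\big(\mathcal Q(u)+h^2\|u\|^2\big).$$

On $\mathbb T$, multiply the Poincaré inequality $\int u^2\le C\int|\nabla u|^2+C\int_{\{f<b-1\}}u^2$ by $e^{-2b/h}$. This bounds the mass outside $B$ by $Ch^{-2}\mathcal Q(u)+Ce^{-2/h}\|u\|^2$.

So the small eigenvalues on $\mathbb R^d$ and on $\mathbb T$ are equal in number and agree up to constant factors. The next min–max value on $\mathbb R^d$ is at least $e^{-o(1/h)}$. This proves (c). ∎

## 6. Proof of Theorem B

The mechanism is a competition between two channels. As $|x|$ grows, a wide channel along $y=0$ goes uphill, while a narrow channel along $y=x^2$ goes downhill. The bottleneck lies where their Gibbs masses are equal, and this place depends on $\kappa$.

### The potential

The equation $\partial_zf=0$ forces $z=0$. Then $\partial_yf=0$ forces $y=0$ or $y=x^2$. On these two curves, $f$ equals $x^{12}+x^{14}$ and $g(x)=-\kappa x^{12}+x^{14}$ respectively.

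So the critical points are the origin and the nondegenerate minima $(\pm x_0,x_0^2,0)$, where $x_0^2=6\kappa/7$ and $f=-S$. The origin is not a local minimum.

Put $\rho=x^{14}+y^6+z^8$. Near infinity, $(x\partial_x+2y\partial_y+z\partial_z)f\ge\rho/C$, so $|\nabla f|\ge\rho^{5/6}/C$. Also $|\operatorname{Hess}f|\le C\rho$ there, and $f$ is bounded below. Hence $f$ is confining. By §5, there are exactly two small eigenvalues, $0$ and $\lambda$.

### Scales

Put
$$V=h^{1/2}|\log h|\quad(\nu=1),\qquad V=h^{5/16}\quad(\nu=2),$$
$$w_1(x)=h^{1/2}x^{-4},\qquad w_2(x)=h^{1/2}x^{-2\nu}.$$
For a large parameter $\tau$, let $x_1=(h\tau)^{1/12}$ and $x_2=(h(\tau+1))^{1/12}$. Then put
$$l=x_2-x_1\asymp h^{1/12}\tau^{-11/12},\qquad V'=w_1(x_1)w_2(x_1)=h(h\tau)^{-(2+\nu)/6}.$$

Choose $\tau$ to be the large solution of $Ve^{-2\tau}=V'e^{2\kappa\tau}$. Then $\tau\asymp|\log h|$ if $\nu=2$, and $\tau\asymp\log|\log h|$ if $\nu=1$. Set
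$$R=\frac{l\,e^{2\tau}}V=\frac{l\,e^{-2\kappa\tau}}{V'}=\frac l{V^{\vartheta}V'^{\,1-\vartheta}}.$$
By substitution, both formulas of Theorem B follow from
$$\lambda\asymp h^{1/2}R^{-1}e^{-2S/h}.\tag{6.1}$$

### Upper bound

For $x\in[x_1,x_2]$, we estimate $\iint e^{-2f/h}\,\mathrm dy\,\mathrm dz$.

Where $|y|^3\le(h/\tau)^{1/2}$, we have $f\ge h\tau-Ch+y^{2\nu}z^2+z^8$. This region contributes at most
$$Ce^{-2\tau}\int_{-1}^1\min(h^{1/8},h^{1/2}|y|^{-\nu})\,\mathrm dy\le CVe^{-2\tau}.$$

On the complementary region, integrate in $z$ and substitute $y^3=h^{1/2}s$. The contribution is at most
$$Ce^{2\kappa\tau}h^{(4-\nu)/6}\int_{|s|\ge\tau^{-1/2}}|s|^{-(2+\nu)/3}e^{-2(s-x^6/\sqrt h)^2}\,\mathrm ds\le CV'e^{2\kappa\tau}.$$
For the last inequality, split the integral at $|s|=\sqrt\tau/2$ and use $x^6/\sqrt h\ge\sqrt\tau$.

Let $u_0(x)$ be the odd function which is $0$ on $[0,x_1]$, affine on $[x_1,x_2]$, and $1$ beyond $x_2$. It is orthogonal to the constants. The estimates above give $\|\nabla u_0\|^2\le C/R$, and Laplace's method gives $\|u_0\|^2\asymp h^{3/2}e^{2S/h}$. This proves the upper bound in (6.1).

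### Lower bound

Let $u$ be smooth, and put $\mathcal E=\|\nabla u\|^2$. In the $(y,z)$-plane, define
$$D_0=\{h^{1/5}\le y\le h^{3/16},\ 0\le z\le\min(h^{1/8},h^{1/2}y^{-\nu})\},$$
$$D(x)=[x^2-w_1(x),x^2]\times[0,w_2(x)]\qquad(x_1\le x\le x_0).$$
The area of $D_0$ is $\asymp V$. Let $A(x)$ and $B(x)$ be the unweighted means of $u(x,\cdot)$ over $D_0$ and $D(x)$.

*The wide channel.* On $[-x_2,x_2]\times D_0$ we have $f\le x^{12}+Ch$. By Cauchy–Schwarz,
$$\big(\operatorname{osc}_{[-x_2,x_2]}A\big)^2\le\frac{C\mathcal E}V\int_{-x_2}^{x_2}e^{2x^{12}/h}\,\mathrm dx\le CR\mathcal E.$$

*The narrow channel.* On $D(x)$ we have $f\le g(x)+Ch$. The derivatives of $w_1$ and $w_2$ are bounded, so $|B'(x)|$ is at most $C$ times the mean of $|\nabla u|$ over $D(x)$. Hence
$$\big(\operatorname{osc}_{[x_1,x_0]}B\big)^2\le C\mathcal E\int_{x_1}^{x_0}h^{-1}x^{4+2\nu}e^{2g/h}\,\mathrm dx\le C\mathcal E\,x_1^{2\nu-7}e^{-2\kappa\tau}\le CR\mathcal E.$$
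Here we used $-g'\ge x^{11}/C$ on $[x_1,x_0/2]$. The rest of the integral is exponentially small.

*Passing between the channels.* Suppose that all segments joining two planar sets $U$ and $U'$ lie in a set $\Omega$. Then the means of $u$ over $U$ and $U'$ satisfy
$$|u_U-u_{U'}|^2\le\frac{4(\operatorname{diam}\Omega)^2}{\min(|U|,|U'|)}\int_\Omega|\nabla u|^2.\tag{6.2}$$
To prove this, integrate along the segment between independent uniform points of $U$ and $U'$. Each intermediate point has density at most $4/\min(|U|,|U'|)$.

For $x\in[x_1,x_2]$, let $P=[0,h^{1/5}]\times[0,w_2(x)]$. All segments from $P$ to $D_0\cup D(x)$ lie in
$$\Omega=\{0\le y\le x^2,\ 0\le z\le h^{1/8},\ y^{2\nu}z^2\le h\}.$$
On this set $f\le h\tau+Ch$, and its diameter is at most $Ch^{1/8}$.

The area $|P|$ is smaller than both $|D_0|$ and $|D(x)|$. Up to logarithms, $V/|P|$ equals $h^{-1/30}$ for $\nu=1$ and $h^{-13/240}$ for $\nu=2$. In both cases $V/|P|\le h^{-1/16}$.

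Apply (6.2) twice and average over $x$. For some $x\in[x_1,x_2]$,
$$|A(x)-B(x)|^2\le\frac{Ch^{1/4-1/16}e^{2\tau}}{Vl}\,\mathcal E=Ch^{3/16}l^{-2}R\mathcal E\le R\mathcal E.$$

*Conclusion.* Let $B_-(x)$ be the mean of $u(-x,\cdot)$ over $D(x)$. The three estimates and their mirror images give
$$|B(x)-B_-(x)|^2\le CR\mathcal E\qquad(x_1\le x\le x_0).\tag{6.3}$$

Now let $u$ be the projection of $u_0$ onto the eigenspace of $\lambda$. The spectrum above $\lambda$ is at least $e^{-o(1/h)}$, so $\|u-u_0\|^2\le e^{-S/h}\|u_0\|^2$.

The set $\{x_0-\sqrt h\le x\le x_0,\ (y,z)\in D(x)\}$ has volume $\asymp h^{3/2}$, and $f\le-S+Ch$ on it. Hence $u$ tends to $1$ in mean square on this set, and to $-1$ on its mirror image. By (6.3), $\mathcal E\ge1/(CR)$. Therefore
$$\lambda=\frac{h^2\mathcal E}{\|u\|^2}\ge\frac{h^2}{CR\|u_0\|^2},$$
which is the lower bound in (6.1). ∎
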